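\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rect}{\operatorname{rect}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tE}{\widetilde{E}}

\begin{document}

\title[On sublevel set and rectangle inequalities]{On the sublevel set and rectangle inequalities of Carbery, Christ and Wright}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer two questions raised by Carbery, Christ and Wright in 1999 about planar inequalities of isodiametric type. Our main theorem states that if $\partial_x\partial_y u\geq 1$ on the unit square, then $|\{|u|\leq\varepsilon\}|\leq C\varepsilon^{1/2}$ with an absolute constant $C$. This is sharp and removes the logarithm from their estimate. The proof rests on a weighted crossing number inequality. We then show that the combinatorial inequality which they proposed as a route to this estimate is false: a subset $E$ of the unit square need not contain the corners of an axis-parallel rectangle of area $c|E|^2$.
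\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation and Preliminaries}

We write $|\cdot|$ for Lebesgue measure and for absolute value, and $\#$ for cardinality. The notation $X\lesssim Y$ means that $X\leq CY$ for an absolute constant $C$. The columns and rows of a set $E\subset\R^2$ are
$$E^x=\{y:(x,y)\in E\},\qquad E_y=\{x:(x,y)\in E\}.$$
All rectangles have sides parallel to the axes.

The isodiametric inequality has several relatives in which the diameter is replaced by the largest value of a determinant. Chen \cite{Chen} studied these for simplices and for sets of matrices. Gressman \cite{Gressman} later proved
$$|E|\leq C_n\sup_{A,A'\in E}|\det(A-A')|^n$$
for Borel sets $E$ of real $n\times n$ matrices. If we identify points of the plane with diagonal $2\times2$ matrices, then $|\det(A-A')|$ is the area of the rectangle with opposite corners $A$ and $A'$. We are concerned with what happens when all four corners must lie in the set. Define
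$$\rect(E)=\sup\{|x-x'|\,|y-y'|:\ (x,y),(x',y),(x,y'),(x',y')\in E\}.$$

This quantity arises from sublevel sets. Let $u$ be a real function on a product of intervals $\Omega=I_1\times I_2$, and suppose that
\begin{equation}\label{monge}
u(x',y')-u(x,y')-u(x',y)+u(x,y)\geq (x'-x)(y'-y)
\end{equation}
whenever $x<x'$ and $y<y'$. For $u\in C^2$ this is the condition $\partial_x\partial_yu\geq1$. It gives at once
\begin{equation}\label{four}
\rect(\{|u|\leq\varepsilon\})\leq4\varepsilon .
\end{equation}

\subsection{The inequality of Carbery, Christ and Wright}

The following estimate comes from the search for a van der Corput lemma in several variables.

\medskip
\noindent{\bf Theorem.} \cite{CCW} {\it If $E\subset[0,1]^2$ is measurable and $\rect(E)\leq\delta\leq\frac12$, then}
\begin{equation}\label{ccw}
|E|\lesssim\big(\delta\log(1/\delta)\big)^{1/2}.
\end{equation}

Indeed, $E_y\cap E_{y'}$ has diameter at most $\delta/|y-y'|$, so by the Cauchy--Schwarz inequality
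$$|E|^2\leq\int|E^x|^2\,dx=\iint|E_y\cap E_{y'}|\,dy\,dy'\leq\int_0^1\!\!\int_0^1\min\Big(1,\frac{\delta}{|y-y'|}\Big)dy\,dy'.$$
By \eqref{four}, a function satisfying \eqref{monge} on $[0,1]^2$ therefore obeys
\begin{equation}\label{ccw2}
|\{|u|\leq\varepsilon\}|\lesssim\big(\varepsilon\log(1/\varepsilon)\big)^{1/2},\qquad 0<\varepsilon\leq\tfrac18 .
\end{equation}
The example $u=-\frac12(x-y)^2$ shows that the exponent $\frac12$ cannot be raised. Two questions were left open in \cite{CCW}; see also the survey \cite{CW}.

\medskip
\noindent{\bf Question 1.} Does \eqref{ccw2} hold without the logarithm?

\noindent{\bf Question 2.} Does \eqref{ccw} hold without the logarithm? That is, is $\rect(E)\gtrsim|E|^2$ for every measurable $E\subset[0,1]^2$?
\medskip

A positive answer to the second question would settle the first. Question 2 is known as Carbery's rectangle problem and appears in Green's list \cite{Green}. The closest earlier result is that of Katz \cite{Katz}. He removed the logarithm from \eqref{ccw} under the further assumption that $E$ does not contain the corners of an axis-parallel hexagon, possibly self-crossing, of unsigned area greater than $\delta$. This does not cover Question 1, since a sublevel set can contain the corners of a large hexagon whose signed area vanishes. To our knowledge, \eqref{ccw} and \eqref{ccw2} have remained the best general bounds.

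\subsection{Our Results}

The two questions have opposite answers. We prove the sublevel set estimate in a scale-invariant form.

\medskip
\noindent{\bf Main Theorem.} {\it There is an absolute constant $C$ with the following property. If $u$ is continuous on $I_1\times I_2$ and satisfies \eqref{monge}, then for all measurable $A\subset I_1$, $B\subset I_2$ of finite measure and all $\varepsilon>0$,}
\begin{equation}\label{main}
|\{(x,y)\in A\times B:\ |u(x,y)|\leq\varepsilon\}|\leq C\big(\varepsilon\,|A|\,|B|\big)^{1/2}.
\end{equation}

\noindent{\bf Corollary A.} {\it If $u\in C^2([0,1]^2)$ and $\partial_x\partial_yu\geq1$, then $|\{|u|\leq\varepsilon\}|\leq C\varepsilon^{1/2}$.}

\medskip
\noindent{\bf Corollary B.} {\it If $n\geq2$, $u\in C^n([0,1]^n)$ and $\partial_1\cdots\partial_nu\geq1$, then $|\{|u|\leq\varepsilon\}|\leq C_n\varepsilon^{1/2^{n-1}}$.}

\medskip
\noindent{\bf Remarks 1.}

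1. Corollary A is sharp by the example above. We make no such claim for Corollary B when $n\geq3$.

2. The logarithm in \eqref{ccw2} appears because every dyadic range of $|y-y'|$ contributes equally. Our proof uses a property of $u$ which \eqref{four} does not record: two of the graphs $x\mapsto u(x,y)$ cross at most once. This yields a bound of Szemer\'edi--Trotter type, and with it a power gain at all scales away from the critical one.

3. The use of crossing numbers to bound incidences is due to Sz\'ekely \cite{Szekely}, and it was applied to tubes by Fu, Gan and Ren \cite{FGR}. A discrete relative, for $0$--$1$ matrices without positive cycles, is due to Pach and Tardos \cite{PT}. The difficulty here is that incidences come in arbitrarily many sizes, and treating the sizes one at a time would bring back a logarithm. Theorem \ref{rich} treats them all with one supply of crossings.

\medskip
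The next result shows that some information beyond \eqref{four} is necessary.

\medskip
\noindent{\bf Theorem C.} {\it There is an absolute constant $c>0$ such that for every sufficiently small $\delta>0$ there is an open set $E\subset[0,1]^2$ with}
\begin{equation}\label{counter}
\rect(E)\leq\delta\qquad\text{\it and}\qquad|E|\geq c\big(\delta\log\log\log(1/\delta)\big)^{1/2}.
\end{equation}

\noindent{\bf Remarks 2.}

1. The building block for Theorem C is the parabola over a finite field, the classical Sidon set going back to Erd\H{o}s and Tur\'an \cite{ET}. We superimpose many thickened parabolas, one for each field in a tower.

2. We do not determine the exact order of growth in Question 2, which lies between \eqref{counter} and \eqref{ccw}.

3. Inequality \eqref{main} says that the integral operator with kernel $\chi_{\{|u|\leq\varepsilon\}}$ is of restricted weak type $(2,2)$ with constant $C\varepsilon^{1/2}$. We do not know whether its $L^2$ norm obeys the same bound.

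\medskip
The Main Theorem is proved in Sections 2 and 3. Theorem C is proved in Section 4, which can be read independently.

\section{Crossing inequalities}

We begin by recalling the Hanani--Tutte theorem, in the weak form that we need.

\begin{lemma}\label{HT}\cite{Hanani,Tutte}
Suppose that a finite simple graph is mapped continuously into the plane so that any two edges without a common vertex have disjoint images. Then the graph is planar. In particular, it has at most three times as many edges as vertices.
\end{lemma}

The theorem is usually stated for drawings in general position. A small perturbation reduces to that case, since disjoint compact images stay disjoint.

In this section and the next, $u$ is continuous on $\Omega=I_1\times I_2$ and satisfies \eqref{monge}. For $a<b$ in $I_1$ and $y\in I_2$, let $\Gamma(y,a,b)$ be the path which runs vertically from $(a,0)$ to $(a,u(a,y))$, follows the graph of $u(\cdot,y)$ over $[a,b]$, and returns vertically to $(b,0)$. The following lemma is a weighted form of the crossing inequality for multigraphs in \cite{Szekely}, with the standard probabilistic proof.

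\begin{lemma}\label{cross}
Let $V\subset I_1$ be finite and $w>0$. For each pair $a<b$ in $V$, let $Y_{ab}\subset I_2$ be a Borel set with $|Y_{ab}|\leq w$. Put
$$X=\sum|\{(y,y')\in Y_{ab}\times Y_{a'b'}:\ \Gamma(y,a,b)\cap\Gamma(y',a',b')\neq\emptyset\}|,$$
the sum being over unordered pairs of disjoint sets $\{a,b\}$, $\{a',b'\}$. Then for $0<p\leq1$,
\begin{equation}\label{crossineq}
\sum_{a<b}|Y_{ab}|\leq\frac{3w\,\#V}{p}+\frac{p^2X}{w}.
\end{equation}
\end{lemma}

\begin{proof}
We draw a random simple graph, making all choices independently. Keep each $a\in V$ with probability $p$ and place it at $(a,0)$. If $a<b$ are both kept, join them with probability $|Y_{ab}|/w$, using the path $\Gamma(y,a,b)$ with $y$ uniformly distributed in $Y_{ab}$.

The expected numbers of vertices and edges are $p\,\#V$ and $p^2\sum|Y_{ab}|/w$. The expected number of pairs of edges which meet but have no common vertex is $p^4X/w^2$. After deleting one edge from each such pair we may apply Lemma \ref{HT}. Hence
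$$\frac{p^2}{w}\sum_{a<b}|Y_{ab}|-\frac{p^4X}{w^2}\leq3p\,\#V,$$
which is \eqref{crossineq}.
\end{proof}

Now fix compact sets $A\subset I_1$ and $B\subset I_2$, and define
$$E=\{(x,y)\in A\times B:|u(x,y)|\leq\tfrac1{12}\},\qquad\tE=\{(x,y)\in\Omega:|u(x,y)|\leq\tfrac14\}.$$

\begin{lemma}\label{basic}
\emph{(i)} $\rect(\tE)\leq1$.

\emph{(ii)} If $y\neq y'$, there is at most one $\tau$ with $u(\tau,y)=u(\tau,y')$.

\emph{(iii)} If $a\leq x\leq b$ and the five points $(a,y)$, $(b,y)$, $(a,y')$, $(b,y')$, $(x,y)$ lie in $E$, then $(x,y')\in\tE$.
\end{lemma}

\begin{proof}
Part (i) is \eqref{four}. For $y\neq y'$, the function $u(\cdot,y')-u(\cdot,y)$ is strictly monotone by \eqref{monge}, which gives (ii). In (iii) this function has absolute value at most $\frac16$ at $a$ and at $b$, and hence at $x$. So $|u(x,y')|\leq\frac16+\frac1{12}=\frac14$.
\end{proof}

For $t\in\R$ let $I(t)=[\lfloor t\rfloor-1,\lfloor t\rfloor+2)$, so that $[t-1,t+1]\subset I(t)\subset[t-2,t+2]$. We measure the local horizontal and vertical size of $\tE$ by
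$$h(x,y)=|\tE_y\cap I(x)|,\qquad v(x,y)=|\tE^x\cap I(y)|.$$
By Fubini's theorem both are positive almost everywhere on $E$. Let
$$E'=\{(x,y)\in E:\ 0<v(x,y)\leq h(x,y)\}.$$
The \emph{weight} of $(x,y)\in E'$ is the number $\eta\in\{8^i:i\in\mathbb Z\}$ with $\eta/8<h(x,y)\leq\eta$. It depends only on $\lfloor x\rfloor$ and $y$. For $F\subset E'$ we write $F[\eta]$ for the set of points of $F$ of weight $\eta$.

The next theorem is our substitute for the Szemer\'edi--Trotter bound on rich points. Its constant does not depend on how many weights occur.

\begin{theorem}\label{rich}
Let $B_0\subset B$ be a Borel set of measure $\beta$, and let $Q\geq200$, $H>0$. Let $F\subset E'\cap(A\times B_0)$ be a Borel set whose points all have weight at most $H$. Suppose that, for every $\eta$, each non-empty column of $F[\eta]$ has measure at least $Q\eta$. Then
\begin{equation}\label{richineq}
|F|\lesssim\frac{\beta^2}{Q^2}+H\beta .
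\end{equation}
\end{theorem}

\begin{proof}
The hypothesis survives if we discard all points of a given weight, or whole columns. So by monotone convergence we may assume that only finitely many weights occur. After splitting $F$ in two, we may also assume that $\lfloor x\rfloor$ has constant parity on $F$.

\medskip
\emph{Step 1: sampling.} For each weight $\eta$ which occurs, put
$$A_\eta=\{x:|F[\eta]^x|\geq Q\eta\},$$
and let $V_\eta$ be a Poisson process of intensity $1/\eta$ on $A_\eta$. Since $|A_\eta|\leq|F[\eta]|/(Q\eta)$,
\begin{equation}\label{vert}
\mathbb E\sum_\eta\eta^2\,\#V_\eta\leq\frac{|F|}{Q}.
\end{equation}

Fix $y\in B_0$ and $k\in\mathbb Z$ with $F_y\cap[k,k+1)\neq\emptyset$. All points of $F$ in this piece of the row have the same weight $\eta$. The piece is a subset of $A_\eta$, and its measure $s$ is at most $h\leq\eta$. If it contains points of $V_\eta$, we call the leftmost one a \emph{stop} of $y$, of weight $\eta$. This happens with probability $1-e^{-s/\eta}$, which lies between $s/(2\eta)$ and $s/\eta$.

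Let $m(y)$ be the sum of the weights of the stops of $y$, and let $M=\int_{B_0}m(y)\,dy$. Then
\begin{equation}\label{mass}
\tfrac12|F|\leq\mathbb EM\leq|F|.
\end{equation}
By the parity assumption, any two stops of $y$ are at distance at least $1$. In Steps 2--4 the sets $V_\eta$ are fixed.

\medskip
\emph{Step 2: edges.} An \emph{edge} of $y$ of weight $\eta$ is an interval $[a,b]$ such that $a<b$ are stops of $y$ of weight $\eta$ and every stop of $y$ in $(a,b)$ has smaller weight. Its \emph{depth} is the integer $j\geq0$ such that the least weight of a stop of $y$ in $[a,b]$ is $8^{-j}\eta$. Let $Y^{\eta,j}_{ab}$ be the set of $y$ for which $[a,b]$ is an edge of weight $\eta$ and depth $j$, and put
$$e_{\eta,j}=\sum_{a<b}|Y^{\eta,j}_{ab}|.$$

If $y$ has $k_\eta$ stops of weight $\eta$, then it has at least $k_\eta-1-\sum_{\eta'>\eta}k_{\eta'}$ edges of weight $\eta$. Multiplying by $\eta$ and summing over $\eta\leq H$, we see that the weights of the edges of $y$ add up to at least $m(y)-\frac87H-\frac17m(y)$. Therefore
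\begin{equation}\label{edges}
\sum_{\eta,j}\eta\,e_{\eta,j}\geq\tfrac67M-\tfrac87H\beta .
\end{equation}

We need two properties of the depth. The first is that
\begin{equation}\label{mult}
|Y^{\eta,j}_{ab}|\leq8^{-j}\eta .
\end{equation}
To see this, fix $y\in Y^{\eta,j}_{ab}$ and a stop $x\in[a,b]$ of $y$ of weight $8^{-j}\eta$. Let $y'\in Y^{\eta,j}_{ab}$. Since $b-a\geq1$, Lemma \ref{basic}(i) gives $|y-y'|\leq1$, and Lemma \ref{basic}(iii) gives $y'\in\tE^x$. As $(x,y)\in E'$, we conclude that
$$|Y^{\eta,j}_{ab}|\leq v(x,y)\leq h(x,y)\leq8^{-j}\eta.$$

The second is that, for all $y$ and $\tau$,
\begin{equation}\label{nest}
\sum_{\text{edges $[a,b]$ of $y$ with }a<\tau<b}2^{-\mathrm{depth}[a,b]}\leq2 .
\end{equation}
Indeed, these edges have distinct weights $\eta_0<\eta_1<\cdots$. The edge of weight $\eta_0$ contains no heavier stop, so it lies inside each of the others. Hence the edge of weight $\eta_i$ has depth at least $\log_8(\eta_i/\eta_0)\geq i$.

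\medskip
\emph{Step 3: crossings.} Let $X_{\eta,j}$ be the quantity $X$ of Lemma \ref{cross} for the set $V_\eta$ and the family $Y^{\eta,j}_{ab}$. We claim that
\begin{equation}\label{crossings}
\sum_{\eta,j}2^{-j}X_{\eta,j}\leq4\beta^2+2M .
\end{equation}
Consider an edge of $y$ and an edge of $y'\neq y$, with the same weight and depth and with four distinct endpoints, whose paths meet. After interchanging $y$ and $y'$ if necessary, one of the following holds.
\begin{itemize}
\item[(a)] There is a point $\tau$ interior to both edges with $u(\tau,y)=u(\tau,y')$.
\item[(b)] An endpoint $x$ of the edge of $y$ is interior to the edge of $y'$, and $u(x,y')$ lies between $0$ and $u(x,y)$. In particular $(x,y')\in\tE$.
\end{itemize}
We count these for each ordered pair $(y,y')\in B_0^2$ and then integrate.

In case (a), the point $\tau$ is determined by $(y,y')$, by Lemma \ref{basic}(ii). For each weight, at most one edge of $y'$ has $\tau$ in its interior. So by \eqref{nest}, case (a) contributes at most $2\beta^2$ to the left side of \eqref{crossings}.

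In case (b), the triple $(y,y',x)$ determines the weight and leaves at most two choices for the pair of edges. If $|y-y'|>1$, then by Lemma \ref{basic}(i) at most one stop $x$ of $y$ satisfies $(x,y')\in\tE$. Such pairs contribute at most $2\beta^2$. For the remaining pairs, fix $y$ and a stop $x$ of $y$ of weight $\eta$. The set of $y'\in\tE^x$ with $|y-y'|\leq1$ has measure at most $v(x,y)\leq\eta$. So these pairs contribute at most $2M$. This proves \eqref{crossings}.

\medskip
\emph{Step 4: summation.} Let $\rho=50/Q\leq\frac14$. By \eqref{mult} we may apply Lemma \ref{cross} with $w=8^{-j}\eta$ and $p=4^{-j}\rho$. After multiplication by $\eta$ it reads
$$\eta\,e_{\eta,j}\leq\frac{3}{\rho}\,2^{-j}\eta^2\,\#V_\eta+\rho^2\,2^{-j}X_{\eta,j}.$$
Summing over $\eta$ and $j$, and using \eqref{edges} and \eqref{crossings}, we obtain
$$\tfrac67M-\tfrac87H\beta\leq\frac6\rho\sum_\eta\eta^2\,\#V_\eta+\rho^2(4\beta^2+2M).$$
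Now $\frac67-2\rho^2\geq\frac23$. Taking expectations and using \eqref{vert} and \eqref{mass} gives
$$\tfrac13|F|\leq\tfrac{6}{50}|F|+10^4\,\frac{\beta^2}{Q^2}+\tfrac87H\beta .$$
Since $|F|$ is finite, \eqref{richineq} follows.
\end{proof}

\section{Sublevel set inequalities}

We keep the notation of Section 2 and prove the Main Theorem first in a normalised form.

\begin{theorem}\label{normal}
If $|A|=|B|=N$, then $|E|\lesssim N$.
\end{theorem}

\begin{proof}
Condition \eqref{monge} is symmetric in $x$ and $y$, and interchanging the variables interchanges $h$ and $v$. It is therefore enough to show that $|E'|\lesssim N$.

For integers $l\geq-1$ put
$$\Delta_l(x,y)=|\{x'\in\tE_y:\ 2^{-l-1}<|x'-x|\leq2^{-l}\}|.$$
Then $h\leq\sum_{l\geq-1}\Delta_l$. If $c_0$ is defined by $c_0\sum_{l\geq-1}2^{-l/6}=1$, it follows that $E'$ is the union of the sets
$$D_l=\{(x,y)\in E':\ \Delta_l(x,y)\geq c_0\,2^{-l/6}h(x,y)\}.$$
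Fix $l$ and write $R=2^l$. We shall prove
\begin{equation}\label{goal}
|D_l|\lesssim R^{-1/6}N,
\end{equation}
and the theorem follows on summing over $l$.

Put $Q=400R^{2/3}$, so that $Q\geq200$. Let $J$ range over the intervals $[iR,(i+1)R)$, $i\in\mathbb Z$. Call a point $(x,y)\in D_l$ of weight $\eta$, with $y\in J$, \emph{rich} if
$$|D_l[\eta]^x\cap J|\geq Q\eta .$$
Let $F$ be the set of rich points and $G=D_l\setminus F$.

\medskip
\emph{The rich points.} Since $\Delta_l\leq1/R$, we have $h\lesssim R^{-5/6}$ on $D_l$. So all weights in $D_l$ are at most some $H\lesssim R^{-5/6}$. For each $J$, Theorem \ref{rich} applies to $F\cap(\R\times J)$ with $B_0=B\cap J$. Since $|B\cap J|\leq R$,
\begin{equation}\label{Fbound}
|F|\lesssim\sum_J\Big(\frac{|B\cap J|^2}{Q^2}+H|B\cap J|\Big)\leq\Big(\frac{R}{Q^2}+H\Big)N\lesssim R^{-1/3}N .
\end{equation}

\medskip
\emph{The remaining points.} Write $g(x,J)=|G^x\cap J|$. In the sums below we include only those $J$ with $g=g(x,J)>0$. The points of $G^x\cap J$ of weight $\eta$ have measure less than $Q\eta$. Hence those of weight at most $g/(4Q)$ have total measure at most $\frac87\cdot\frac g4<\frac g2$. At all other points of $G^x\cap J$ we have $h>g/(32Q)$. Thus
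$$g(x,J)\leq\frac{64Q}{g(x,J)}\int_{G^x\cap J}h(x,y)\,dy .$$
We sum over $J$, integrate over $x\in A$, and use $h\lesssim R^{1/6}\Delta_l$ on $D_l$. By Fubini's theorem,
$$|G|\lesssim QR^{1/6}\int_A\ \int_{\frac1{2R}<|x'-x|\leq\frac1R}\ \sum_J\frac{|G^x\cap\tE^{x'}\cap J|}{g(x,J)}\,dx'\,dx .$$
By Lemma \ref{basic}(i), the set $G^x\cap\tE^{x'}$ has diameter less than $2R$, so it meets at most three of the intervals $J$. Each term of the inner sum is at most $1$. Therefore
\begin{equation}\label{Gbound}
|G|\lesssim QR^{1/6}\cdot\frac NR\lesssim R^{-1/6}N .
\end{equation}
Together, \eqref{Fbound} and \eqref{Gbound} give \eqref{goal}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By inner regularity we may assume that $A$ and $B$ are compact, and we may assume that they have positive measure. Choose $s,t>0$ with $st=12\varepsilon$ and $|A|/s=|B|/t$, and call this common value $N$. The function $u(sx,ty)/(st)$ again satisfies \eqref{monge}. Applying Theorem \ref{normal} to it and to the sets $s^{-1}A$, $t^{-1}B$, we find that the left side of \eqref{main} is
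$$\lesssim stN=\big(12\varepsilon|A||B|\big)^{1/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollaries A and B]
Corollary A is the case $A=B=[0,1]$, and it is also the case $n=2$ of Corollary B. For $n\geq3$ we use induction. Let $W_z\subset[0,1]^{n-1}$ be the section of $W=\{|u|\leq\varepsilon\}$ at $x_n=z$. For $z\neq z'$, the function $(u(\cdot,z')-u(\cdot,z))/(z'-z)$ satisfies the hypothesis in dimension $n-1$. On $W_z\cap W_{z'}$ its absolute value is at most $2\varepsilon/|z-z'|$. By the Cauchy--Schwarz inequality,
$$|W|^2\leq\iint|W_z\cap W_{z'}|\,dz\,dz'\leq C_{n-1}\int_0^1\!\!\int_0^1\Big(\frac{2\varepsilon}{|z-z'|}\Big)^{1/2^{n-2}}dz\,dz'.$$
The last integral converges because the exponent is at most $\frac12$.
\end{proof}

\section{Rectangle inequalities}

We now turn to Theorem C. The sets will have the form $\{(g,g'):g-g'\in S\}$ for a subset $S$ of a finite abelian group. The group is laid out along $[0,1]$ in such a way that the rectangles which do occur are thin.

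Let $m\geq9$ be a power of $3$ and let $L=3^m-1$. Take a tower of finite fields
$$k_0\subset k_1\subset\dots\subset k_L=k,\qquad\#k_j=q_j=m^{2^j},\qquad q=q_L .$$
Let $\pi_j=2^{j-L}\,\mathrm{Tr}_{k/k_j}$ be the normalised trace. It is a $k_j$-linear projection of $k$ onto $k_j$, and $\pi_i\pi_j=\pi_i$ for $i\leq j$. Put
$$K_j=\ker\pi_j,\qquad M_j=k_j\cap K_{j-1},\qquad U_j=M_1\oplus\dots\oplus M_j .$$
Then $k=k_0\oplus M_1\oplus\dots\oplus M_L$, and $\pi_j$ is the projection onto $k_j=k_0\oplus U_j$ in this decomposition. Also
$$K_0\supset K_1\supset\dots\supset K_L=\{0\},\qquad\#K_j=q/q_j,\qquad\#U_j=q_j/m .$$

Each $M_j$ has dimension at least $2$ over $\mathbb F_3$. Choose two independent $\mathbb F_3$-linear functionals $\psi_j,\psi_j'$ on $M_j$, and extend them to $k$ by zero on the other summands. For $1\leq e\leq m$ let $\chi_e=\psi'_{3^{e-1}}$.

Write each $j\in\{1,\dots,L\}$ in base $3$ as $j=\sum_{e=1}^mj_e3^{e-1}$, and define $e(j)$ by $3^{e(j)-1}\leq j<3^{e(j)}$. Set
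$$T_j=\{t\in U_j:\ \psi_j(t)=1,\ \chi_e(t)=j_e\ \text{ for }1\leq e\leq m\}.$$
The conditions with $e>e(j)$ hold automatically on $U_j$, and the other $e(j)+1$ conditions are independent. Hence
\begin{equation}\label{Tsize}
\#T_j=3^{-e(j)-1}q_j/m .
\end{equation}
An element $t\in T_j$ determines $j$ through the values $\chi_e(t)$. We call $j$ the \emph{level} of $t$.

Finally, list the elements of $k_0$ as $\sigma_1,\dots,\sigma_m$. In the group $\mathcal G=U_L\times k$, define
$$S=\bigcup_{j=1}^L\big\{\big(t,\,(t+\sigma_{e(j)})^2+w\big):\ t\in T_j,\ w\in K_j\big\}.$$
There are $2\cdot3^{e-1}$ levels $j$ with $e(j)=e$. So \eqref{Tsize} gives
\begin{equation}\label{Ssize}
\#S=\sum_{j=1}^L\#T_j\cdot\frac q{q_j}=\frac qm\sum_{e=1}^m\frac29=\frac{2q}9,\qquad\#\mathcal G=\frac{q^2}m .
\end{equation}

\begin{lemma}\label{sidon}
Let $s_1,\dots,s_4\in S$ have first coordinates $t_1,\dots,t_4$. If $s_1+s_4=s_2+s_3$, then $t_1=t_2$ or $t_1=t_3$.
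\end{lemma}

\begin{proof}
We have $t_1+t_4=t_2+t_3$. So the conclusion says that $\{t_1,t_4\}=\{t_2,t_3\}$, and it is unaffected by interchanging $s_1$ with $s_4$, or $s_2$ with $s_3$.

Let $j$ be the highest of the four levels. The functional $\psi_j$ equals $1$ on $T_j$ and vanishes on all lower levels. Hence the numbers of terms of level $j$ on the two sides of $t_1+t_4=t_2+t_3$ agree modulo $3$. They are therefore equal, and there are two cases.

\medskip
\emph{All four terms have level $j$.} Applying $\pi_j$ to the second coordinates removes the terms $w$. With $\sigma=\sigma_{e(j)}$ we get
$$0=(t_1+\sigma)^2+(t_4+\sigma)^2-(t_2+\sigma)^2-(t_3+\sigma)^2=2(t_1-t_2)(t_1-t_3),$$
as required.

\medskip
\emph{One term on each side has level $j$.} We may assume that these are $t_1$ and $t_2$. Put
$$D=t_1-t_2=t_3-t_4,$$
and suppose that $D\neq0$. Every $\chi_e$ vanishes at $t_1-t_2$, so $t_3$ and $t_4$ have the same level $i<j$. In particular $D\in k_i$.

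The second coordinates of $s_1-s_2=s_3-s_4$ give
$$D\,(2t_1-D+2\sigma_{e(j)})-D\,(2t_3-D+2\sigma_{e(i)})\in K_i .$$
We apply $\pi_i$, which is $k_i$-linear, and divide by $2D$. This yields
$$\pi_i(t_1)+\sigma_{e(j)}=t_3+\sigma_{e(i)} .$$
Now $\pi_0$ vanishes at $t_1$ and $t_3$. Applying it shows that $e(i)=e(j)$, and so $\pi_i(t_1)=t_3$.

For $e\leq e(i)$ we have $3^{e-1}\leq i$, and hence $\chi_e\circ\pi_i=\chi_e$. Therefore
$$j_e=\chi_e(t_1)=\chi_e(t_3)=i_e\qquad\text{for all }e\leq e(i)=e(j).$$
This forces $i=j$, a contradiction. So $D=0$, that is, $t_1=t_2$.
\end{proof}

\begin{theorem}\label{example}
Let $\delta_m=m/q^2$. There is an open set $E\subset[0,1]^2$ with
$$\rect(E)\leq\delta_m,\qquad|E|^2=\tfrac4{81}\,m\,\delta_m .$$
\end{theorem}

\begin{proof}
Consider the chain of subgroups
$$\{0\}\times K_L\subset\dots\subset\{0\}\times K_1\subset U_1\times k\subset\dots\subset U_L\times k=\mathcal G .$$
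Divide $[0,1]$ into $\#\mathcal G$ open intervals of length $\delta_m=1/\#\mathcal G$. Label them $I_g$, $g\in\mathcal G$, so that every coset of every subgroup in the chain labels a block of consecutive intervals. This is possible because the subgroups are nested. Let
$$E=\bigcup_{g-f\in S}I_g\times I_f .$$
By \eqref{Ssize}, $|E|=\#S/\#\mathcal G=2m/(9q)$, which is the stated value.

Take a rectangle with corners in $E$, say with $x\in I_g$, $x'\in I_{g'}$, $y\in I_f$ and $y'\in I_{f'}$. The elements
$$s_1=g-f,\qquad s_2=g'-f,\qquad s_3=g-f',\qquad s_4=g'-f'$$
belong to $S$ and satisfy $s_1+s_4=s_2+s_3$.

Suppose first that $t_1=t_2$, so that also $t_3=t_4$. Let $j$ be the higher of the levels of $t_1$ and $t_3$. Two elements of $S$ with the same first coordinate, of level $j$, differ by an element of $\{0\}\times K_j$. Hence
$$g-g'=s_1-s_2=s_3-s_4\in\{0\}\times K_j,\qquad f'-f=s_1-s_3\in U_j\times k .$$
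By the choice of the labelling,
$$|x-x'|\,|y-y'|\leq\Big(\frac q{q_j}\,\delta_m\Big)\Big(\frac{q_j\,q}{m}\,\delta_m\Big)=\delta_m .$$
By Lemma \ref{sidon}, the only other possibility is $t_1=t_3$. This is treated in the same way, with the two sides of the rectangle interchanged.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\delta\leq\delta_9$, and choose the power $m$ of $3$ with $\delta_{3m}<\delta\leq\delta_m$. Since $1/\delta_m\leq m^{2^{3^m}}$ for every $m$, we have
$$\log\log\log(1/\delta)\leq\log\log\log(1/\delta_{3m})\lesssim m .$$
Let $n=\lceil(\delta_m/\delta)^{1/2}\rceil$, so that $n^2\leq4\delta_m/\delta$. Place $n$ copies of the set from Theorem \ref{example}, scaled by $1/n$, along the diagonal of $[0,1]^2$, and let $E$ be their union. Different copies share no row or column, so a rectangle with corners in $E$ has all its corners in one copy. Therefore
$$\rect(E)\leq\frac{\delta_m}{n^2}\leq\delta,\qquad|E|^2=\frac{4m\delta_m}{81n^2}\geq\frac{m\delta}{81},$$
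and \eqref{counter} follows.
\end{proof}

\end{document}
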